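\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\GG{{\mathcal G}}
\def\VV{{\mathcal V}}
\def\YY{{\mathcal Y}}
\def\CC{{\mathcal C}}
\def\HH{{\mathfrak H}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Hyperelliptic jacobians]{Hyperelliptic jacobians and powers of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Statement of results}

Let $C$ be a smooth projective complex curve of genus $g\ge2$. Its jacobian $J(C)$ is always taken with the canonical principal polarization. The $n$-torsion of an abelian variety $X$ is denoted by $X_n$, and the class number of the imaginary quadratic order of discriminant $D$ by $h(D)$. For a prime $p$ we put $k=\bar\F_p$, and we let $W$ be the ring of Witt vectors of $k$ and $K=W[1/p]$.

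The endomorphism algebra of $J(C)$ contains a $g\times g$ matrix algebra exactly when $J(C)$ is isogenous to $E^g$ for an elliptic curve $E$. Elkin and Zarhin \cite{EZ} met this case while studying curves $y^2=f(x)$ with $\deg f=r+1$ and Galois group $\PSL_2(\F_r)$, $r\equiv\pm3\bmod 8$: it is the only alternative to absolute simplicity that their theorem allows. Whether it can occur in large genus is part of a question of Ekedahl and Serre \cite{ES}, who asked if curves whose jacobians are isogenous to products of elliptic curves have bounded genus. (Genus $1777$ occurs \cite{Auf}.)

Non-constant families of curves with $J(C)$ isogenous to $E^g$ were studied by Kukulies \cite{Kuk} and by Lu and Zuo \cite{LZ}. For individual curves over number fields, Chen, Lu and Zuo \cite{CLZ} bounded $g$ in terms of the degree of a field of definition, the degree of the isogeny and the height of $E$, assuming the Sato--Tate law for $E$. When $E$ has complex multiplication they needed only the degree of the field. See also \cite{Park}. These bounds do not control the powers of a given $E$ over $\C$, because the degree of the field is unbounded in the isogeny class of $E^g$. The recent preprint \cite{Chen} on the Coleman--Oort conjecture gives finiteness of CM jacobians in each large genus separately, but no bound for the genus.

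For hyperelliptic curves we remove all conditions on the field and on the isogeny.

\begin{thm}\label{main}
For every elliptic curve $E$ over $\C$ there is an integer $g_0(E)$ such that, for $g\ge g_0(E)$, the abelian variety $E^g$ is not isogenous to the jacobian of any complex hyperelliptic curve.
\end{thm}

The main case is that of a curve without complex multiplication and with algebraic $j$-invariant. To describe the bound, suppose that $\End(E)=\Z$ and fix a model of $E$ over $F=\Q(j(E))$. Let $I$ be the index in $\GL_2(\hat\Z)$ of the image of $\Gal(\bar F/F)$ acting on the torsion of $E$. It is finite, by \cite{Se72} if $j(E)$ is algebraic and by \cite[Ch.~6]{Lang} otherwise.

\begin{defn}
A pair $(p,D)$ is \emph{attached to $E$} if $p\ge37$ is a prime, $D<-4$, and for some embedding $F\hookrightarrow K$ the curve $E_K$ has good ordinary reduction whose endomorphism ring has discriminant $D$.
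\end{defn}

\begin{thm}\label{bound}
Let $C$ be a complex hyperelliptic curve of genus $g$ with $J(C)$ isogenous to $E^g$.
\begin{itemize}
\item[(i)] Suppose that $\End(E)=\Z$. Let $(p_1,D_1),\dots,(p_n,D_n)$ be pairs attached to $E$ such that the $D_i$ are distinct and
$$\sum_{i=1}^n\frac{h(D_i)}{p_i}\ge 3I.$$
Then $g<2\max_i p_i^3$.
\item[(ii)] Suppose that $E$ has complex multiplication. Then $g<2p^3$ for every prime $p\ge11$ that splits in $\End(E)\otimes\Q$.
\end{itemize}
\end{thm}

\begin{rem}
The bound depends on $E$, and non-hyperelliptic curves are not treated. So the question of Ekedahl and Serre is not settled here in its full generality.
\end{rem}

Here is the idea of the proof of (i). Varying $E$ moves $J(C)$ along a modular curve. At an ordinary prime $p$ that is small compared with $g$, the Serre--Tate parameters force the stable reduction of $C$ to break into at least $g/2p$ pieces. The resulting splitting of the jacobian lifts to characteristic zero, at a point of the modular curve lying over the canonical lift of $E\bmod p$. As $p$ varies and $C$ runs through its conjugates, we obtain more such points than the zeros of theta series permit.

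Comparing a curve with the canonical lift of its jacobian modulo $p^2$ is an idea of Dwork and Ogus \cite{DO}. The points that appear in Lemma \ref{small} are Cartier points, for which see \cite{Baker}. Our computations at a node are $p$-adic versions of the classical expansions of period matrices \cite{Yam}, which are applied to Shimura curves in \cite[Sect.~3]{Chen}.

Section \ref{theta} deals with theta divisors. In Section \ref{jac} we state the local result (Theorem \ref{local}) and a lemma on discriminants (Lemma \ref{diverge}), and deduce Theorems \ref{main} and \ref{bound} from them. The local result is proved in Sections \ref{cartier} and \ref{nodes}, and the lemma in Section \ref{disc}. We end with examples.

\section{Theta divisors over modular curves}\label{theta}

\begin{defn}
Let $X$ be a principally polarized complex abelian variety of dimension $g$ with a symmetric theta divisor $\Theta$. Its \emph{mean multiplicity} is
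$$\mu(X)=4^{-g}\sum_{a\in X_2}\mult_a\Theta .$$
\end{defn}

This number does not depend on $\Theta$, and it is unchanged when $X$ is conjugated by an automorphism of $\C$.

\begin{lem}\label{mean}
\begin{itemize}
\item[(i)] If $X$ is a product of $b$ nonzero principally polarized abelian varieties, then $\mu(X)\ge b/4$.
\item[(ii)] If $C$ is hyperelliptic of genus $g$, then $\mu(J(C))\le\sqrt g/2$.
\end{itemize}
\end{lem}

\begin{proof}
The function $\mu$ is additive on products. It is at least the proportion of odd theta characteristics, which is at least $1/4$. This gives (i).

By Riemann's singularity theorem, $\mu(J(C))$ is the mean of $h^0$ over the theta characteristics of $C$. These correspond, up to complement, to the sets $S$ of branch points with $\#S\equiv g+1\bmod 2$, and $h^0=|g+1-\#S|/2$ \cite[Ch.~IIIa, Sect.~6]{Mum}. The mean of $(g+1-\#S)^2$ over such sets is $(g+1)/2\le g$. Now (ii) follows from the Cauchy--Schwarz inequality.
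\end{proof}

Fix a positive definite symmetric integer matrix $S$ of size $g$, a multiple $N\ge3$ of $\det S$, and a subgroup $H\subset((\Z/N\Z)^2)^g$. Let $Y$ be an elliptic curve over an algebraically closed field of characteristic zero, with a level structure $\phi:(\Z/N\Z)^2\cong Y_N$. The matrix $S$ defines a polarization $\lambda_S$ of $Y^g$ with kernel in $Y_N^g$. We assume that $\phi(H)$ is a maximal isotropic subgroup of $\ker\lambda_S$. This condition does not depend on $(Y,\phi)$, since $\phi$ lifts to an isomorphism of $\hat\Z^2$ with the Tate module, under which the Weil pairing becomes a unit multiple of the determinant. Thus
$$X(Y,\phi):=Y^g/\phi(H)$$
is principally polarized. Let $\YY$ be the set of isomorphism classes of pairs $y=(Y,\phi)$ over $\C$. It is a union of copies of $\Gamma(N)\backslash\HH$, indexed by the primitive $N$th roots of unity.

\begin{thm}\label{count}
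Let $\mu_0$ be the minimum of $\mu(X(y))$ on $\YY$. Then
$$\sum_{y\in\YY}\bigl(\mu(X(y))-\mu_0\bigr)\le\frac{g+2\mu_0}{24}\,\#\GL_2(\Z/N\Z).$$
\end{thm}

\begin{proof}
The group $\Aut(\C)$ permutes the components of $\YY$ transitively, so the minimum is $\mu_0$ on each of them. Fix a component. The abelian variety over $\tau\in\HH$ is $\C^g/\{\tau a+b:(a,b)\in\Lambda\}$ for a fixed unimodular symplectic lattice $\Lambda\subset\Q^g\oplus\Q^g$. Choose a symplectic basis of $\Lambda$ half of which lies in $0\oplus\Q^g$. The period matrix is then $\tau A+B$, where $A,B$ are rational symmetric matrices and $A$ is positive definite.

For each of the $4^g$ half-integral characteristics $\epsilon$ put $\vartheta_\epsilon(z,\tau)=\vartheta[\epsilon](z,\tau A+B)$. Let $m_\epsilon(\tau)$ be its multiplicity at $z=0$, and let $m_\epsilon=\min_\tau m_\epsilon(\tau)$. Each minimum is attained outside a discrete set, so the mean of the $m_\epsilon$ is $\mu_0$. The heat equation reads
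\begin{equation}\label{heat}
4\pi i\,\partial_\tau\vartheta_\epsilon=\sum_{j,l}A_{jl}\,\partial_{z_j}\partial_{z_l}\vartheta_\epsilon .
\end{equation}
Choose a homogeneous polynomial $P$ of degree $m_\epsilon$ such that
$$\psi_\epsilon(\tau):=\bigl(P(\partial_z)\vartheta_\epsilon\bigr)(0,\tau)$$
is not identically zero. By \eqref{heat} and the minimality of $m_\epsilon$, multiples of the quadratic form $A$ contribute nothing to $\psi_\epsilon$. So we may take $P$ harmonic with respect to $A$. Then $\psi_\epsilon$ is a finite linear combination of theta series with harmonic coefficient $P$, attached to rational cosets of lattices. Hence it is a holomorphic modular form of weight $g/2+m_\epsilon$ on a congruence subgroup $\Gamma\subset\Gamma(N)$ \cite[Sect.~2]{Shi}. We take the same $\Gamma$ for all $\epsilon$.

By \eqref{heat}, the $r$th derivative of $\psi_\epsilon$ is a $z$-derivative of $\vartheta_\epsilon$ of order $m_\epsilon+2r$. Therefore $\psi_\epsilon$ vanishes at $\tau$ to order at least $(m_\epsilon(\tau)-m_\epsilon)/2$. Summing over representatives of $\Gamma\backslash\HH$, we get from the valence formula
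$$\sum_\tau(m_\epsilon(\tau)-m_\epsilon)\le\frac{g+2m_\epsilon}{12}\,[\PSL_2(\Z):\Gamma].$$
Take the mean over $\epsilon$, divide by $[\Gamma(N):\Gamma]$ and sum over the components. Since $[\PSL_2(\Z):\Gamma(N)]=\#\SL_2(\Z/N\Z)/2$, the theorem follows.
\end{proof}

\section{Hyperelliptic jacobians and canonical lifts}\label{jac}

Let $p\ge11$, and let $v$ be the valuation of $\bar K$ with $v(p)=1$. Let $R$ be a complete noetherian local $W$-algebra with residue field $k$, and $X$ a principally polarized abelian scheme over $R$ with ordinary closed fibre $X_0$. Put $T=T(X_0)=\varprojlim X_0(k)_{p^n}$, with a $\Z_p$-basis $e_1,\dots,e_g$. Serre--Tate theory attaches to $X$ a symmetric bilinear form
$$q:T\times T\to1+\mathfrak m_R$$
and a functorial isomorphism $u\mapsto\omega_u$ from $T\otimes R$ to the module of invariant differentials. For $u\in T$, the reduction of $\omega_u$ is fixed by the Cartier operator. We use the following properties, for which see \cite[Sects.~2--4]{Katz} and \cite{Del} with its appendix.

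\begin{itemize}
\item[(A)] A homomorphism of closed fibres lifts if and only if it is compatible with the forms $q$. In particular, a polarized splitting $X_0=\prod X_i$ lifts if and only if $q(T(X_i),T(X_j))=1$ for $i\ne j$. If $X$ is isogenous to $Y^g$, where $Y$ is an elliptic curve with parameter $q_Y$, then $q(T,T)^{p^r}\subset q_Y^{\Z_p}$ for some $r$.
\item[(B)] If $R$ is a power series ring over $W$, there are classes $\xi_1,\dots,\xi_g$ in $H^1_{\rm dR}(X/R)$, dual up to a common sign to the $\omega_{e_j}$, such that
$$\nabla\omega_u=\sum_j\xi_j\otimes d\log q(u,e_j)\qquad(u\in T).$$
If $R=W$, with Frobenius $\sigma$, the crystalline Frobenius satisfies
$$\Phi\omega_u=p\,\omega_u+\sum_j(\sigma-p)\bigl(\log q(u,e_j)\bigr)\,\xi_j .$$
\end{itemize}

Fix $q_1\in W$ with $v(q_1-1)=1$, and put
$$\GG=\{z\in\bar K:\ v(z-1)>0,\ \log z\in\Q_p\log q_1\}.$$
The next statement is proved in Section \ref{nodes}. It places no restriction on the ramification of $L$.

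\begin{thm}\label{local}
Let $C$ be a hyperelliptic curve of genus $g\ge2p^3$ over a finite extension $L$ of $K$. Suppose that $J(C)$ has good ordinary reduction $X_0$ and that $q(T,T)\subset\GG$. Then $X_0$ is a product of $b>g/2p$ nonzero principally polarized abelian varieties $X_1,\dots,X_b$ such that
$$q(T(X_i),T(X_j))\subset q_1^{\Z_p}\qquad(i\ne j).$$
\end{thm}

\begin{lem}\label{lift}
Let $E$ be an elliptic curve over $W$ with ordinary reduction and parameter $q_E\ne1$, and let $E'$ be the canonical lift of its reduction. Let $S,N,H$ be as in Section \ref{theta}, with $g\ge2p^3$ and $v(N)\ge v(q_E-1)$. There is an isomorphism $\iota:E_N\to E'_N$ over $\bar K$ with the following property. Whenever $X(E,\phi)$ is a hyperelliptic jacobian, $X(E',\iota\phi)$ is a product of more than $g/2p$ nonzero principally polarized abelian varieties.
\end{lem}

\begin{proof}
Put $n=v(N)$ and $a=v(q_E-1)-1$. Take $q_1\in1+pW$ with $q_1^{p^a}=q_E$, and $t_0\in\bar K$ with $t_0^{p^{n-a}}=q_1$. Put $W'=W[\zeta_{p^n}]$ and $R=W'[[t-1]]$, and let $\mathcal E/R$ be the deformation with parameter $t^{p^n}$. Its fibres at $t=t_0$ and $t=1$ are $E$ and $E'$. Since the parameter is a $p^n$th power, $\mathcal E_{p^n}\cong\mu_{p^n}\times\Z/p^n\Z$ \cite[Sects.~8.7--8.9]{KM}. Thus $\mathcal E_N$ comes from a group scheme over $W'$ with constant generic fibre. This defines $\iota$.

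The closure of $\phi(H)$ over $W'$ is finite and flat. Dividing $\mathcal E^g$ by it, we get an abelian scheme $\mathcal X/R$. The closure is isotropic for $\lambda_S$ by flatness, so $\mathcal X$ is principally polarized. Its fibres at $t_0$ and $1$ are $X(E,\phi)$ and $X(E',\iota\phi)$.

Let $z\in R$ be a value of the form $q$ of $\mathcal X$. By (A), $z^{p^r}=t^c$ for some $r$ and some $c\in\Z_p$. Reduction to $k[[t-1]]$ shows that $p^r$ divides $c$. Hence $z=\zeta t^{c'}$, with $c'\in\Z_p$ and $\zeta$ a root of unity. In particular $z(t_0)\in\GG$, and Theorem \ref{local} gives a splitting $\prod X_i$ of the closed fibre.

Suppose that $z$ is a value on $T(X_i)\times T(X_j)$ with $i\ne j$. Then $z(t_0)\in q_1^{\Z_p}\subset t_0^{\Z_p}$. The latter group is torsion-free, so $\zeta=1$ and $z(1)=1$. By (A), the splitting lifts to the fibre at $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bound}]
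We use freely that the property of being a hyperelliptic jacobian is not affected by an extension of algebraically closed fields.

(i) Assume that $g\ge2p_i^3$ for all $i$. Choose an isogeny $E^g\to J(C)$. As $\End(E)=\Z$, the polarization of $J(C)$ pulls back to some $\lambda_S$. For the same reason $q_E\ne1$ at each of the $n$ given embeddings of $F$. Choose $N$ so divisible that Lemma \ref{lift} applies to all of them. Then $J(C)=X(E,\phi_0)$ for suitable $H$ and $\phi_0$. Lemma \ref{mean}(ii) and $p_i\ge37$ give
$$\mu_0\le\frac{\sqrt g}2\le\frac{g}{16p_i}.$$

Put $G=\#\GL_2(\Z/N\Z)$. For $\gamma\in\Aut(\C/F)$ we have $X(E,\gamma\phi_0)=J(C^\gamma)$. So $X(E,\phi)$ is a hyperelliptic jacobian for at least $G/I$ level structures $\phi$. Extend the $i$th embedding to $\bar F$ and apply Lemma \ref{lift}. We obtain a curve $E'$ with complex multiplication by the order of discriminant $D_i$, and at least $G/I$ level structures $\phi'$ on it for which $X(E',\phi')$ has more than $g/2p_i$ factors.

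The curve $E'$ descends to $\bar\Q$, and the same property holds for its $h(D_i)$ conjugates over $\C$. Their only automorphisms are $\pm1$. By Lemma \ref{mean}(i), we have found at least $h(D_i)G/2I$ points $y\in\YY$ with
$$\mu(X(y))-\mu_0\ge\frac g{8p_i}-\frac g{16p_i}=\frac{g}{16p_i}.$$
Distinct $D_i$ give distinct points. Theorem \ref{count} yields
$$\frac{gG}{32I}\sum_i\frac{h(D_i)}{p_i}\le\frac{(g+\sqrt g)G}{24}\le\frac{gG}{12}.$$
Hence $\sum h(D_i)/p_i\le8I/3$, contrary to the hypothesis.

(ii) Here $E$ and $C$ descend to $\bar\Q$, which we embed in $\bar K$. The curve $E$ has ordinary reduction and is isogenous to the canonical lift of that reduction. By (A), the values of $q$ for $J(C)$ are roots of unity, so they lie in $\GG$ for any choice of $q_1$. The group $q_1^{\Z_p}$ is torsion-free. If $g\ge2p^3$, the splitting of Theorem \ref{local} therefore lifts to $J(C)$. This is impossible, since the theta divisor of a jacobian is irreducible.
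\end{proof}

The proof of the next lemma is postponed to Section \ref{disc}.

\begin{lem}\label{diverge}
Suppose that $\End(E)=\Z$. The sums $\sum h(D_i)/p_i$, taken over finite sets of pairs attached to $E$ with distinct $D_i$, are unbounded.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}]
If $E$ has complex multiplication, apply Theorem \ref{bound}(ii). Otherwise Lemma \ref{diverge} supplies the pairs required in Theorem \ref{bound}(i).
\end{proof}

\section{The Cartier operator}\label{cartier}

In this section $p=2m+1\ge11$, and $C_0:y^2=f(x)$ is an ordinary curve over $k$ of genus $g\ge2p^3$, with $\deg f=2g+2$. Sums over $\alpha$ run through the roots of $f$. Let $V_d$ be the space of polynomials of degree at most $d$, and identify $V=V_{g-1}$ with $H^0(C_0,\Omega^1)$ by $P\mapsto P\,dx/y$. The Cartier operator $\CC$ is bijective on $V$. The form $\CC(P)\,dx$ is the image of $Pf^m dx$ under the Cartier operator of the line. Thus, for any rational function $G$,
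\begin{equation}\label{car}
\CC(P)^p=-(Pf^m)^{(p-1)},\qquad
\bigl(\Res_\alpha G\,\CC(P)\,dx\bigr)^p=\Res_\alpha G^pPf^m\,dx .
\end{equation}
We also use a consequence of the residue theorem: for $\gamma\in V_{2g+1}$,
\begin{equation}\label{dual}
\sum_\alpha\frac{\gamma(\alpha)S(\alpha)}{f'(\alpha)}=0\ \text{ for all }S\in V_{2g-d}
\quad\Longleftrightarrow\quad\deg\gamma\le d .
\end{equation}

\begin{lem}\label{first}
Let $\eta$ be a linear form on $V_{2g-2}$ such that $\eta(PQ)=\eta(\CC(P)\CC(Q))^p$ for all $P,Q\in V$. Then $\eta=0$.
\end{lem}

\begin{proof}
Write $\eta(S)=\sum_\alpha c_\alpha\Res_\alpha S\,dx/f$, and let $\gamma\in V_{2g+1}$ take the value $c_\alpha^p$ at $\alpha$. Put
$$B_j(P,Q)=\sum_\alpha\gamma(\alpha)\Res_\alpha\frac{P\,(Qf^m)^{(j)}}{f^{m+1}}\,dx .$$
By \eqref{car}, the hypothesis says that $B_{p-1}(P,Q)=-\eta(PQ)$ on $V\times V$. We have
$$B_j(P,xQ)-B_j(xP,Q)=jB_{j-1}(P,Q).$$
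It follows that $B_{p-2},\dots,B_0$ vanish on $V_{g-p}\times V_{g-p}$. For $B_0$, this means by \eqref{dual} that $\deg\gamma\le2p$. Put $\theta=\gamma'$. If $\theta=0$, then $\gamma$ is the $p$th power of a polynomial of degree at most $2$, and $\eta=0$ by \eqref{dual}. So we assume that $\theta\ne0$.

We next derive a differential equation for $f$. As $m=-1/2$ in $k$,
$$\frac{(Qf^m)''}{f^{m+1}}=\frac{Q''}f+Q'\Bigl(\frac1f\Bigr)'+\frac38\,Q\Bigl(\frac1f\Bigr)''-\frac{Qf''}{8f^2}.$$
After integration by parts, the first three terms contribute nothing to $B_2$, by \eqref{dual}. Hence $\sum\gamma(\alpha)\Res_\alpha Sf''dx/f^2=0$ for $S\in V_{2g-2p}$. Also $\sum\Res_\alpha\gamma Sf''dx/f^2=0$, as there is no pole at infinity. Subtracting, we get
$$\sum_\alpha\frac{\theta(\alpha)f''(\alpha)S(\alpha)}{f'(\alpha)^2}=0\qquad(S\in V_{2g-2p}).$$
By \eqref{dual}, $\theta f''=a_1f'+b_1f$ with $a_1,b_1\in V_{2p}$. Differentiation and induction give
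\begin{equation}\label{ode}
\theta^lf^{(l+1)}=a_lf'+b_lf,\qquad a_l,b_l\in V_{2pl}.
\end{equation}

Near a root put $t=x-\alpha$ and $f=f'(\alpha)\,t\,u(t)$. Let $A_\alpha(P)$ be the coefficient of $t^m$ in $Pu^m$. Then $(Qf^m)^{(p-1)}\equiv-f'(\alpha)^mA_\alpha(Q)$ and $u^{-m-1}\equiv u^m$ modulo $t^p$. Therefore
\begin{equation}\label{AA}
\eta(PQ)=\sum_\alpha\frac{\gamma(\alpha)A_\alpha(P)A_\alpha(Q)}{f'(\alpha)}.
\end{equation}
By \eqref{ode}, for $l\le m$ there is $d_l\in V_{2pl}$ such that the coefficient of $t^l$ in $u^m$ is $d_l(\alpha)/\theta(\alpha)^l$ at every root with $\theta(\alpha)\ne0$. At these roots $A_\alpha(P)=P^\sharp(\alpha)$, where
$$P^\sharp=\sum_{i=0}^m\frac{P^{(i)}d_{m-i}}{i!\,\theta^{m-i}},\qquad\deg P^\sharp\le\deg P+2pm.$$
Suppose that $\theta^p$ divides $P$ and that $\deg P\le g-2p^2$, and let $Q\in V$. Then $\theta^{m+1}$ divides $P^\sharp$. So $P^\sharp Q^\sharp$ is a polynomial divisible by $\theta$, of degree at most $2g-2p$. Its value is $A_\alpha(P)A_\alpha(Q)$ at every root, both being zero if $\theta(\alpha)=0$. By \eqref{AA} and \eqref{dual}, $\eta(PQ)=0$.

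Thus the space $U=\{P\in V:\eta(PV)=0\}$ contains all multiples of $\theta^p$ of degree at most $g-2p^2$. Since $\deg\theta^p<2p^2$ and $g\ge2p^3$, for each point of $C_0$ there is a differential in $U$ that vanishes there to order exactly $p^3-1$. Its image under $\CC^3$ does not vanish at that point. But $\CC(U)\subset U$, by the hypothesis and the surjectivity of $\CC$. So $U$ has no base points, and it contains two elements $P_1,P_2$ that are coprime as binary forms of degree $g-1$. The space $P_1V+P_2V$ has dimension $2g-1$ and is killed by $\eta$. Hence $\eta=0$.
\end{proof}

\begin{lem}\label{second}
For each root $\alpha$ let $\delta_\alpha$ be a polynomial with $\delta_\alpha'=x^{p-1}-(x-\alpha)^{p-1}$, and put
$$B(P,Q)=\sum_\alpha\Res_\alpha\frac{\delta_\alpha PQ^p}{f^{m+1}}\,dx .$$
There is no $c\in k$ such that $B(P,Q)=c\,B(\CC(P),\CC(Q))^p$ for all $P,Q\in V$.
\end{lem}

\begin{proof}
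Suppose that $c$ exists. Put $G_\alpha=\delta_\alpha\,\CC(1)^p/f^{m+1}$. Let $\Psi$ be the sum over $\alpha$ of the principal parts at $\alpha$ of
$$\frac{\delta_\alpha}{f^{m+1}}-cf^mG_\alpha^p .$$
Take $P=x^i$ and $Q=x^{pj}$ in $V$. Since $\CC(Q)=x^j\CC(1)$, the assumed identity and \eqref{car} give
$$\sum_\alpha\Res_\alpha x^{i+p^2j}\,\Psi\,dx=0.$$
As $g\ge p^2$, the exponents $i+p^2j$ include all integers from $0$ to $g-1+p(g-p)$. Hence $\deg\Psi\le-(p+1)g+p^2-1$, and the rational function $\Psi_1=f^{m+1}\Psi$ has degree at most $p^2+p$. Here degree means order of pole at infinity. Near $\alpha$,
$$\Psi_1=\delta_\alpha-c\,(fG_\alpha)^p+O\bigl((x-\alpha)^{m+1}\bigr).$$
So $\Psi_1'-x^{p-1}$ is a polynomial of degree less than $2g+2$ that vanishes at all the roots of $f$. Thus $\Psi_1'=x^{p-1}$. This is absurd, because $x^{p-1}dx$ is not exact.
\end{proof}

\section{Proof of Theorem \ref{local}}\label{nodes}

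We begin with the group $\GG$. Put $\beta_i=1/(p^i(p-1))$ for $i\ge0$. Let $\VV$ consist of the non-negative integers and the numbers
$$\beta_0>\beta_0-\beta_1>\beta_1>\beta_1-\beta_2>\beta_2>\cdots .$$
Note that $\beta_{i-1}-\beta_i=p^{-i}$.

\begin{lem}\label{group}
Let $z,z'\in\GG\setminus\{1\}$.
\begin{itemize}
\item[(i)] We have $v(z-1)\in\VV$. If $v(z-1)\ge1$, then $z\in q_1^{\Z_p}$.
\item[(ii)] If $v(z-1)=v(z'-1)$, then the residue of $(z'-1)/(z-1)$ lies in $\F_p$.
\end{itemize}
\end{lem}

\begin{proof}
If $v(z-1)>\beta_0$, then $v(z-1)=v(\log z)\in\Z$ and $z=\exp\log z\in q_1^{\Z_p}$. If $v(z-1)=\beta_0$, then $v(z^p-1)>1$, so $z\in\mu_p\,q_1^{\Z_p}$. In both cases the assertions are clear. If $v(z-1)<\beta_0$, let $i$ be least with $p^iv(z-1)\ge\beta_0$. Then $(z^{p^i}-1)/(z-1)^{p^i}$ has residue $1$, and $p^iv(z-1)<2$. By the previous cases $p^iv(z-1)$ is $\beta_0$ or $1$, and both assertions follow.
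\end{proof}

Enlarging $L$, we may assume that $C$ has a stable model over the ring of integers $\mathcal O$ of $L$. Let $C_0$ be its closed fibre.

\begin{lem}\label{singular}
The curve $C_0$ is singular.
\end{lem}

\begin{proof}
Suppose that it is smooth, and use the notation of Section \ref{cartier}. Write the reduction of $\omega_u$ as $P_u\,dx/y$. The $P_u$ with $u\in T$ span $V$ and are fixed by $\CC$.

The universal deformation ring of $C_0$ with its involution is $W[[t_1,\dots,t_{2g-1}]]$. Its tangent space over $k$ is dual to the space of invariant quadratic differentials, which is $V_{2g-2}\,dx^2/f$. By (B), the derivative of $q(u,w)$ along a tangent vector $\eta$ is $\eta(P_uP_w)$, up to a common sign. The products $P_uP_w$ span $V_{2g-2}$, so some $2g-1$ of the functions $q(u,w)-1$ form a system of coordinates.

The curve $C$ corresponds to values $t_i\in\mathfrak m_{\mathcal O}$. Let $\pi$ be one of smallest valuation, and suppose that $v(\pi)<1$. Then $(t_i/\pi)$ reduces to a tangent vector $\eta\ne0$, and $(q(u,w)-1)/\pi$ reduces to $\pm\eta(P_uP_w)$. By Lemma \ref{group}(ii), we may rescale $\eta$ so that all $\eta(P_uP_w)$ lie in $\F_p$. The bilinear forms $\eta(PQ)$ and $\eta(\CC(P)\CC(Q))^p$ then coincide, contrary to Lemma \ref{first}.

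Hence $v(t_i)\ge1$ for all $i$. By Lemma \ref{group}(i), all values of $q$ lie in $q_1^{\Z_p}\subset W$. So $t_i\in W$, and $C$ has a smooth model over $W$, with branch points $\tilde\alpha\in W$.

Lift Frobenius by $x\mapsto x^p$ away from the branch points. Near the point over $\tilde\alpha$, lift it by $z\mapsto z^p$, where $z^2=x-\tilde\alpha$. The two images of $x$ differ by $p\delta_\alpha$, where
$$\delta_\alpha=\bigl(x^p-\sigma(\tilde\alpha)-(x-\tilde\alpha)^p\bigr)/p .$$
Therefore the image of $p^{-1}\Phi\omega_w$ in $H^1(C_0,\mathcal O_{C_0})$ is represented by the cocycle $\pm\delta_\alpha(P_w/y)^p$. Its pairing with $\omega_u$ is $\pm2B(P_u,P_w)$, with $B$ as in Lemma \ref{second}. By (B), this pairing is also the residue of $\pm(p^{-1}\log q(u,w))^p$. Consequently all $B(P_u,P_w)$ lie in $\kappa\F_p$, where $\kappa\ne0$ is the residue of $(p^{-1}\log q_1)^p$. It follows that
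$$B(P,Q)=\kappa^{1-p}B(\CC(P),\CC(Q))^p,$$
since both sides are linear in $P$ and $p$-linear in $Q$ and they agree on the $P_u$. This contradicts Lemma \ref{second}.
\end{proof}

As $J(C)$ has good reduction, $C_0$ is a tree of smooth curves, and $X_0$ is the product of their jacobians. For a subcurve $Z$ let $T(Z)$ be the corresponding summand of $T$.

The hyperelliptic involution acts as $-1$ on $X_0$, so it preserves the components of positive genus. These include the leaves of the tree. Hence it preserves every component and fixes every node. Since $p$ is odd, it acts nontrivially on each component. It would have only two fixed points on a rational component, so stability rules out such components. Thus each component $Z$ is a double cover of the line, of genus $g(Z)\ge1$, and its nodes are among its $2g(Z)+2$ ramification points.

Fix a node $e$. It divides $C_0$ into two sides $C_1,C_2$; let $Z_1\subset C_1$ and $Z_2\subset C_2$ be the components through $e$. Let $R_0$ be the universal deformation ring of the pair of pointed curves $C_1,C_2$ with their involutions. It is a power series ring over $W$, and the smoothing parameters of the other nodes are among its variables (take invariants in \cite[Sect.~1]{DM}). Choose odd formal coordinates $x,y$ along the two marked sections and glue by $xy=s$. This gives the universal deformation of $C_0$ with its involution, over $R=R_0[[s]]$. The curve $C$ arises from a local homomorphism $R\to\mathcal O$, and valuations of elements of $R$ are taken after applying it. The smoothing parameters have finite valuation, since $C$ is smooth.

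Over $R$, every global differential is anti-invariant. Near $e$ we may therefore write
$$\omega_u=\sum_{n\ge1\ \rm odd}\bigl(a_n(u)x^n+b_n(u)y^n\bigr)\frac{dx}x,\qquad a_n(u),\,b_n(u)\in R.$$
The Kodaira--Spencer class of $s\partial_s$ is represented by $\pm x\partial_x$ on a punctured neighbourhood of $e$ in the first side. Pairing it with $\omega_u\omega_w$ and using (B), we get
\begin{equation}\label{KS}
s\,\partial_s\log q(u,w)=\pm\sum_ns^n\bigl(a_n(u)b_n(w)+b_n(u)a_n(w)\bigr),
\end{equation}
with a sign independent of $u,w\in T$.

Now let $u\in T(C_1)$ and $w\in T(C_2)$. Modulo $s$ the jacobian is a product. So $b_n(u)$, $a_n(w)$ and $q(u,w)-1$ are divisible by $s$, and \eqref{KS} gives
\begin{equation}\label{lead}
q(u,w)\equiv1\pm s\,a_1(u)b_1(w)\pmod{s^2}.
\end{equation}
Choose $u_1\in T(Z_1)$ and $w_1\in T(Z_2)$ such that $a_1(u_1)$ and $b_1(w_1)$ are units. Then $v(s)=v(q(u_1,w_1)-1)$. Hence the smoothing parameter of every node has valuation in $\VV$.

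\begin{lem}\label{small}
Every component of $C_0$ has genus at most $(p-1)/2$.
\end{lem}

\begin{proof}
By Lemma \ref{singular}, every component passes through a node, so it suffices to treat $Z_1$. By \eqref{lead} and Lemma \ref{group}(ii), the residue of $a_1(u)/a_1(u_1)$ lies in $\F_p$ for all $u\in T(Z_1)$. So the space of regular differentials on $Z_1$ that vanish at $e$ is spanned by reductions of forms $\omega_u$ with $u\in T(Z_1)$. It is therefore stable under the Cartier operator. If $2g(Z_1)-2\ge p-1$, this space contains a form with a zero of order exactly $p-1$ at the ramification point $e$. The Cartier operator sends that form to one that does not vanish at $e$, a contradiction.
\end{proof}

\begin{lem}\label{thick}
If $C_1$ and $C_2$ both have genus at least $2$, then $v(s)\ge1$.
\end{lem}

\begin{proof}
We compute the valuation of a $2\times2$ minor and show that it is incompatible with $v(s)<1$.

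\emph{Step 1: the choice of the minor.} For linear forms $a,b$ on $T$ put
$$[a,b]_u=a(u_1)b(u_2)-a(u_2)b(u_1),$$
and define $[a,b]_w$ in the same way. We choose $u_2\in T(C_1)$ and $s_1\in R_0$ so that $[a_1,a_3]_u\in s_1R^*$.

If $g(Z_1)\ge2$, then $a_1$ and $a_3$ are independent on the regular differentials of $Z_1$. We take $s_1=1$ and a suitable $u_2\in T(Z_1)$.

If $g(Z_1)=1$, then $Z_1$ meets another component $Z\subset C_1$ at a node $e'$. Let $s_1$ be the smoothing parameter of $e'$. Choose $u_2\in T(Z)$ whose differential on $Z$ does not vanish at $e'$. On the side of $e'$ that contains $Z_1$, the form $\omega_{u_2}$ is divisible by $s_1$. The expansion at $e'$ shows that $\omega_{u_2}/s_1$ restricts to a form on $Z_1$ with a pole of order exactly $2$ at $e'$. Being anti-invariant, it has no residues at the other nodes, so it is regular elsewhere. Its ratio to $\omega_{u_1}$ is thus a coordinate on the quotient of $Z_1$ by the involution. At $e$ this ratio is $c+c'x^2+\cdots$ with $c'\ne0$, which gives $[a_1,a_3]_u\in s_1R^*$.

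In both cases $s_1$ divides $q(u_2,w)-1$ for all $w\in T(C_2)$. Choose $w_2$ and $s_2$ in the same way on the other side, and put
$$q_{ij}=q(u_i,w_j),\qquad v_{ij}=v(q_{ij}-1),\qquad\nu=v(s)=v_{11}.$$
We may assume that $v_{21}>\nu$. This is automatic if $s_1\ne1$. If $s_1=1$, Lemma \ref{group}(ii) allows us to achieve it by subtracting an integer multiple of $u_1$ from $u_2$. Likewise we may assume that $v_{12}>\nu$.

\emph{Step 2: $s^2$ divides $[a_1,b_1]_u$.} Let $c_i\in R_0$ be the value of $a_1(u_i)$ at $s=0$, and put $\omega=c_1\omega_{u_2}-c_2\omega_{u_1}$. The coefficients $a_1(\omega)$ and $b_1(\omega)$ are divisible by $s$. By \eqref{KS} and (B), $\nabla_{\partial_s}\omega$ vanishes at $s=0$.

Extend scalars from $R_0$ to its field of fractions, so that the two sides become smooth curves of characteristic zero. Away from $e$ the formal family is constant in $s$. Hence the restriction of $(\omega/s)|_{s=0}$ to the punctured second side is exact. It is also regular at the puncture, because $s$ divides $a_1(\omega)$. So it is zero, and $s^2$ divides $b_1(\omega)$. Finally, $b_1(\omega)\equiv[a_1,b_1]_u\bmod s^2$.

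\emph{Step 3: the determinant.} Modulo $s^5$, the matrix $M=(s\partial_s\log q_{ij})$ is, up to sign, a sum of three matrices of rank at most one:
$$s\,a_1(u_i)b_1(w_j)+s\,b_1(u_i)a_1(w_j)+s^3a_3(u_i)b_3(w_j).$$
The last two are divisible by $s^3$. Therefore
$$\det M\equiv s^2[a_1,b_1]_u[b_1,a_1]_w+s^4[a_1,a_3]_u[b_1,b_3]_w\pmod{s^5}.$$
The first term is divisible by $s^5$, by Step 2 and because $s$ divides $a_1(w_j)$.

The substitution $s\mapsto-s$ lifts to the family, as the identity on one side and the involution on the other. So $\log q_{ij}$ is an odd series in $s$. Write $(\log q_{ij})=sM_1+s^3M_3+\cdots$ over $R_0[1/p]$. Then $M=sM_1+3s^3M_3+\cdots$ and $\det M_1=0$, whence $\det M\equiv3\det(\log q_{ij})\bmod s^5$.

Put $\ell(z)=(z-1)-(z-1)^2/2+(z-1)^3/3$. The element $\det(\ell(q_{ij}))$ of $R$ is divisible by $s_1s_2$, and it is congruent to $\det(\log q_{ij})$ modulo $s^5$. With Step 1, this shows that
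$$\det(\ell(q_{ij}))\in s^4s_1s_2R^* .$$

\emph{Step 4: valuations.} We have $v(\ell(q_{ij}))=v_{ij}$. So one of the following relations holds, with all of its terms finite and hence in $\VV$:
\begin{align}
\nu+v_{22}&=v_{12}+v_{21},\label{r1}\\
v_{22}&=3\nu+v(s_1)+v(s_2),\label{r2}\\
v_{12}+v_{21}&=4\nu+v(s_1)+v(s_2).\label{r3}
\end{align}
If a finite sum $\sum n_j\beta_j$ with integers $|n_j|\le8$ is an integer, then all $n_j$ vanish. Indeed, the last nonzero $n_j$ would be divisible by $p$ or by $p-1$. Hence the relation that holds remains true when each term is replaced by its coefficient of a given $\beta_i$.

Suppose that $\nu<1$, so that $\nu$ is $\beta_i$ or $\beta_{i-1}-\beta_i$. Let $c:\VV\to\{0,\pm1\}$ be the coefficient of $\beta_i$, with its sign chosen so that $c(\nu)=1$. From the ordering of $\VV$ we see that $c(a)\le0$ for $a>\nu$, and that $c(a)=0$ if moreover an element of $\VV$ lies strictly between $\nu$ and $a$.

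In \eqref{r1} we have $v_{22}>v_{12}>\nu$, so applying $c$ gives $1$ on the left and at most $0$ on the right. In \eqref{r2} and \eqref{r3} it gives at most $0$ on the left and at least $1$ on the right. This contradiction proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{local}]
Cut $C_0$ at every node both of whose sides have genus at least $2$. Each piece consists of one component $Z$ and at most $2g(Z)+2$ elliptic tails. By Lemma \ref{small}, its genus is at most $3(p-1)/2+2<2p$. So there are more than $g/2p$ pieces; let the $X_i$ be their jacobians.

Let $u\in T(X_i)$ and $w\in T(X_j)$ with $i\ne j$. Then $q(u,w)-1$ is divisible by the smoothing parameter of a node at which we have cut. By Lemma \ref{thick}, $v(q(u,w)-1)\ge1$. By Lemma \ref{group}(i), $q(u,w)\in q_1^{\Z_p}$.
\end{proof}

\section{Proof of Lemma \ref{diverge}}\label{disc}

Put $j=j(E)$. Suppose first that $j$ is transcendental, and take $p=37$. Every element of $k$ has a transcendental lift to $W$, to which we may send $j$. For all but finitely many elements of $k$ this gives good ordinary reduction. So infinitely many pairs $(37,D)$ are attached to $E$, and we are done.

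Now let $F$ be a number field. Implied constants may depend on $E$. The supersingular primes of $E$ have density zero \cite{Se81}. So there is a set $\mathcal P$ of primes $p\ge37$, of positive lower density, each lying below an unramified prime $\mathfrak p$ of $F$ of degree one and of good ordinary reduction. Fix one $\mathfrak p$ for each $p$, and let $D_p$ be the corresponding discriminant. Then $|D_p|<4p$.

We bound the number of primes with the same discriminant. Let $j_D$ be a singular modulus of discriminant $D$, let $H_D$ be its minimal polynomial, and let $\hgt$ be the absolute logarithmic Weil height. The number $H_D(j)$ is nonzero. By Deuring's lifting theorem, it is divisible by $\mathfrak p$ whenever $D_p=D$. Hence
\begin{equation}\label{fibre}
\sum_{p\in\mathcal P,\ D_p=D}\log p\le[F:\Q]\hgt(H_D(j))\ll h(D)\bigl(1+\hgt(j_D)\bigr).
\end{equation}
In particular, each $D$ occurs only finitely often. Let $\chi$ be the primitive character of $\Q(\sqrt D)$. The Faltings height of a curve with invariant $j_D$ is at most
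$$\frac14\log|D|+\frac12\,\frac{L'}{L}(1,\chi)+O(1)$$
by \cite{NT}; see also \cite{Hab}. Comparing it with the height of the $j$-invariant \cite{Sil}, we get
\begin{equation}\label{height}
\hgt(j_D)\ll\log|D|+\bigl|(L'/L)(1,\chi)\bigr|.
\end{equation}

We avoid exceptional zeros by a device of Maier \cite{Maier}. By the Landau--Page theorem \cite[Ch.~11]{MV}, there is $c>0$ such that the $L$-functions of the primitive quadratic characters of conductor at most $Y$ have between them at most one real zero greater than $1-c/\log Y$. Call $Y$ \emph{good} if they have none greater than $1-c/(2\log Y)$. If $Y$ is not good, because of a zero $\beta$, then the number $Y'>Y$ defined by $\beta=1-c/(2\log Y')$ is good. So there are arbitrarily large good $Y$. For such $Y$, all these characters satisfy $(L'/L)(1,\chi)\ll\log Y$ \cite[Th.~11.4]{MV}.

Let $Y$ be large and good, and put $\mathcal P_Y=\mathcal P\cap[\sqrt Y,Y/4]$. By \eqref{fibre} and \eqref{height}, each $D$ equals $D_p$ for only $O(h(D))$ primes $p\in\mathcal P_Y$. For each $D$ that occurs, let $p(D)$ be the least such prime. Then
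$$\sum_D\frac{h(D)}{p(D)}\gg\sum_{p\in\mathcal P_Y}\frac1p\gg1 .$$
For large $Y$ these discriminants avoid any given finite set. So we may add up any number of such sums, with pairwise disjoint sets of discriminants $D<-4$. \qed

\section{Examples}

\begin{ex}
The jacobian of $y^2=x(x^{10}+11x^5-1)$ is isogenous to $E^5$, where $E$ is the curve $y^2=x(x^2+11x-1)$ \cite{Pau}. Here $j(E)=2^8\cdot124^3/5^3$ is not an integer, so $\End(E)=\Z$. By Theorem \ref{main}, only finitely many other powers of $E$ are isogenous to hyperelliptic jacobians. Given an upper bound for $I$, one finds an admissible $g_0(E)$ by listing ordinary reductions of $E$ until the sum in Theorem \ref{bound}(i) is large enough. Lemma \ref{diverge} guarantees that this process stops.
\end{ex}

\begin{ex}
Let $r\equiv3\bmod8$ be a prime power, and suppose that a complex hyperelliptic jacobian of dimension $(r-1)/2$ is isogenous to a power of an elliptic curve with complex multiplication by $\Q(\sqrt{-r})$. This is the second alternative of \cite[Th.~1.1]{EZ}. By Theorem \ref{bound}(ii), no prime $p$ with $11\le p\le((r-1)/4)^{1/3}$ splits in $\Q(\sqrt{-r})$. No assumption on the Galois group of the defining polynomial is needed.
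\end{ex}

\end{document}
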